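\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpbar}{\bar{\Q}_p}
\newcommand{\hecke}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
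\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pbar}{\bar{\mathfrak{p}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Reg}{Reg}
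\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Tr}{Tr}

\title[On anticyclotomic main conjectures in families]{On anticyclotomic main conjectures for Coleman families and universal deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the anticyclotomic Iwasawa main conjecture at a split prime $p$, as an integral equality, over the whole self-dual big Hecke algebra attached to the mod $p$ representation of an ordinary elliptic curve. No condition at $p$ is imposed on the deformations. We deduce both divisibilities of the Heegner class main conjecture for Coleman families of any slope with this residual representation, which answers in this case a question of Jetchev, Loeffler and Zerbes. We also obtain the main conjecture for newforms with arbitrary ramification at $p$, and a converse to Kolyvagin's theorem for generalized Heegner cycles.
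\end{abstract}

\maketitle

\section{Introduction}

The main conjecture of Perrin-Riou \cite{PR} predicts that the torsion in the anticyclotomic Selmer group of an ordinary elliptic curve is measured by the square of the index of the Heegner points. Howard \cite{How04} proved one divisibility with the method of Kolyvagin systems, and he later extended the conjecture to Hida families \cite{How07}. For elliptic curves with surjective mod $p$ representation, at primes $p>3$ that split in the imaginary quadratic field, the equality is now a theorem of Burungale, Castella and Skinner \cite{BCS}. For higher weights and Hida families see \cite{LPV} and \cite{CW}.

Mastella and Zerman \cite{MZ} placed the Euler system side of these results in a single framework, that of a self-dual representation $\T$ of rank $2$ over a complete local ring $\calR$ of any dimension. They obtain one divisibility when $\calR$ is a discrete valuation ring, and they single out Coleman families as a case to be treated. A big Heegner class over a Coleman family was built by Jetchev, Loeffler and Zerbes \cite{JLZ}, and in another way by B\"uy\"ukboduk and Lei \cite{BL}. The problem of formulating and proving a main conjecture for it is raised in \cite[Section 1.1]{JLZ}.

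In this article we fix the residual representation and prove the full main conjecture for all its modular deformations $(\calR,\T)$ at once. We then deduce the main conjecture for Coleman families.

Let $p\ge7$ and let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$ such that the representation $\bar\rho$ on $E[p]$ is surjective. Let $M$ be a tame level and let $K$ be an imaginary quadratic field in which the primes dividing $Mp$ split. The remaining hypotheses are listed in Assumption \ref{ass:main}. Write $\Gamma$ for the Galois group of the anticyclotomic $\Zp$-extension of $K$ and $W$ for the Witt vectors of $\bar\F_p$. In Section \ref{sec:hecke} we introduce the local Hecke algebra $\hecke$ which parametrizes the self-dual twists, lifting $\bar\rho$, of all $p$-adic eigenforms of tame level $\Gamma_0(M)$. A \emph{modular deformation} is a couple $(\calR,\T)$ obtained from $\hecke$ by base change.

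Such a $\T$ need not be ordinary or trianguline at $p$. We therefore use the Selmer module $X(\T)$ defined by the relaxed condition at one prime above $p$ and the strict condition at the other. Its analytic counterpart is an element $\calL(\T)$ that specializes to the square of the $p$-adic $L$-function of Bertolini--Darmon--Prasanna \cite{BDP}. On both sides the Euler factors at $M$ are removed.

\begin{theoremx}[Theorem \ref{th:universal}]\label{thm:A}
For every modular deformation $(\calR,\T)$ of $\bar\rho$, the $\calR$-module $X(\T)$ is free of finite rank, and
\[
\Fitt_{\calR[[\Gamma]]}X(\T)=(\calL(\T))
\]
as ideals of $(\calR\hat\otimes W)[[\Gamma]]$.
\end{theoremx}

The ring $\calR$ need not be regular, reduced or flat over $\Zp$. Taking for $\calR$ a valuation ring, we get the main conjecture for the newforms lifting $\bar\rho$ of every even weight and every level at $p$, including those that are supercuspidal at $p$ (Corollary \ref{cor:newforms}).

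Let now $\calF$ be a Coleman family, over a small affinoid $V$, whose self-dual twist lifts $\bar\rho$. Let $Y$ be the product of $V$ with the space of characters of $\Gamma$. The triangulation of $\calF$ defines Selmer sheaves $\calH^1$ and $\calH^2$ on the surface $Y$, and the big Heegner class $z_\calF$ of \cite{JLZ} is a section of $\calH^1$.

\begin{theoremx}[Theorem \ref{th:coleman} and Corollary \ref{cor:converse}]\label{thm:B}
The sheaf $\calH^1$ is invertible, the sheaf $\calH^2$ has rank one, and
\[
\Char(\calH^2_\tors)=\Char(\calH^1/\calO_Y z_\calF)^2.
\]
Moreover, at every point $y\in Y$, the class $z_\calF(y)$ is non-zero if and only if the Selmer group at $y$ has dimension one.
\end{theoremx}

In particular, a generalized Heegner cycle occurring in $Y$ has non-zero $p$-adic Abel--Jacobi image whenever its Bloch--Kato Selmer group has dimension one. No hypothesis on the localization of that group at $p$ is needed.

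We do not run a Kolyvagin system argument over $\hecke$ or over $Y$. The Euler system enters through the divisibility of Kobayashi and Ota \cite{KO} for a single newform of level prime to $p$, which holds up to a power of $p$ depending on the form. We observe that the self-dual twists of these newforms span a dense subspace of the depleted $p$-adic forms of weight zero, and that the $p$-adic $L$-function is a bounded linear map on that space. On the algebraic side, the Selmer complex is given by one square matrix over $\hecke[[\Gamma]]$. Weierstrass division over $\hecke$ then removes the unknown powers of $p$ and gives a divisibility over the whole deformation space. The theorem of \cite{BCS} shows that the quotient is a unit. Theorem \ref{thm:B} follows by duality from the explicit reciprocity law of \cite{JLZ}.

The idea of moving a main conjecture along congruences is due to Greenberg--Vatsal \cite{GV} and Emerton--Pollack--Weston \cite{EPW}. The closest results in our setting are those of Lei--M\"uller--Xia \cite{LMX}, Lei--Zhao \cite{LZ} and Nguyen \cite{Ngu}. They compare two classical forms, and to transfer the conjecture they require one divisibility for the second form. Cyclotomic main conjectures over universal deformation rings are studied by Nakamura \cite{Nak23} and Fouquet--Wan \cite{FW}, where the density of crystalline points plays a similar role. The existence of $p$-adic $L$-functions over such rings was put forward by Loeffler \cite{Loe}.

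Two restrictions remain. We do not treat primes that are inert or ramified in $K$, although $z_\calF$ exists there too. For other residual representations our method needs the main conjecture for one form as an input (Remark \ref{rk:other}).

Section \ref{sec:family} constructs the two sides of the conjecture and Section \ref{sec:iwasawa} proves Theorem \ref{thm:A}. Section \ref{sec:examples} treats newforms and Coleman families. Appendix \ref{app:image} checks the hypothesis of \cite{KO} on Galois images.

\subsection{Notation}
We fix embeddings of $\bar\Q$ into $\mathbb C$ and $\Qpbar$. The letter $\calO$ denotes the ring of integers of a large enough finite extension of $\Q_p$. For a complete local Noetherian $\Zp$-algebra $\calR$ with finite residue field, we put $\calR_W=\calR\hat\otimes_{\Zp}W$. We write $\Fr_v$ for an arithmetic Frobenius and $\varepsilon$ for the cyclotomic character, which has Hodge--Tate weight $1$.

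Newforms have trivial character. If $f=\sum a_n(f)q^n$ is a newform of weight $2r$, then $V_f$ is the twist of its Galois representation with determinant $\varepsilon$ and $\Tr(\Fr_\ell^{-1}\mid V_f)=a_\ell(f)\ell^{-r}$ for almost all $\ell$. We write $T_f$ for a stable $\calO$-lattice in it. For $\ell\ne p$ we set
\[
P_\ell(f,X)=\det(1-\Fr_\ell^{-1}X\mid V_f^{I_\ell}).
\]
By local-global compatibility, $P_\ell(f,X)^{-1}=\sum_{i\ge0}a_{\ell^i}(f)\ell^{-ir}X^i$.

\section{Hecke algebras, $L$-functions and Selmer complexes}\label{sec:family}

In this section we attach a $p$-adic $L$-function and a Selmer complex to every modular deformation. Both constructions commute with base change.

\subsection{The arithmetic picture}

\begin{assumption}\label{ass:main}
The following hypotheses hold throughout.
\begin{enumerate}[label=(\alph*)]
\item $p\ge7$, the elliptic curve $E/\Q$ has good ordinary reduction at $p$, and the representation $\bar\rho\colon G_\Q\to\GL_2(\F_p)$ on $E[p]$ is surjective;
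\item $M$ is a multiple of the conductor of $E$ with $p\nmid M\varphi(M)$, and $\ell^2\mid M$ for every prime $\ell\mid M$;
\item $K$ is an imaginary quadratic field of odd discriminant different from $-3$ and class number prime to $p$, in which every prime dividing $Mp$ splits.
\end{enumerate}
\end{assumption}

The last condition in (b) can always be achieved by replacing $M$ with $M^2$. Write $(p)=\p\pbar$, where $\p$ is induced by our embedding, and choose an ideal $\fM$ with $\calO_K/\fM\cong\Z/M$. Let $S$ be the set of primes of $K$ dividing $Mp$, and let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$.

Both primes above $p$ are totally ramified in the anticyclotomic $\Zp$-extension. For $v\mid M$, let $\gamma_v\in\Gamma$ be the image of $\Fr_v$. We have $\gamma_{\bar v}=\gamma_v^{-1}$. Moreover $\gamma_v\ne1$: if $x$ generates a non-trivial power of $v$, then $x/\bar x$ is not a root of unity.

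\subsection{The self-dual Hecke algebra}\label{sec:hecke}

For $N\mid M$, let $\calV(N)$ be the $\Zp$-module of $p$-adic cusp forms of weight zero on $\Gamma_0(N)$. These are the functions on the ordinary locus of the $p$-adic completion of $X_0(N)$ that vanish at the cusps. We use the following standard facts \cite{Katz,Gou}.
\begin{enumerate}[label=(V\arabic*)]
\item The $q$-expansion embeds $\calV(N)$ in $\Zp[[q]]$ with torsion-free cokernel.\label{V1}
\item Let $\Theta\colon\Zp^\times\to\calO^\times$ be a continuous character. If $g=\sum a_nq^n$ is a $p$-adic cusp form over $\calO$ of weight $\Theta^2$ and tame level $\Gamma_0(N)$, then
\[
g^\dagger:=\sum_{p\nmid n}\Theta(n)^{-1}a_nq^n\in\calV(N)\otimes\calO.
\]
This applies to classical cusp forms of weight $2r$ on $\Gamma_0(Np^a)$, for which we always take $\Theta(x)=x^r$.\label{V2}
\item Modulo $p^m$, every element of $\calV(N)$ is congruent to a classical cusp form on $\Gamma_0(N)$ of weight divisible by $2(p-1)p^m$. One multiplies by a high power of $E_{p-1}$ and lifts.\label{V3}
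\end{enumerate}
Let $g^\flat$ be obtained from $g^\dagger$ by deleting the terms with $(n,M)>1$. If $f$ is a newform of level $Np^a$ with $N\mid M$, and $B_\ell$ is the operator $q\mapsto q^\ell$, then
\begin{equation}\label{eq:depletion}
f^\flat=\prod_{\ell\mid M}P_\ell(f,B_\ell)\,f^\dagger.
\end{equation}
Since $\deg P_\ell(f,X)=\max(0,2-\ord_\ell N)$ and $\ell^2\mid M$, this lies in $\calV(M)\otimes\calO$.

Let $\mathcal N_k$ be the finite set of newforms of weight at most $k$ and level dividing $M$. For $(n,Mp)=1$, put
\[
t_n=(a_n(f^\flat))_f\in\prod_{f\in\mathcal N_k}\Qpbar.
\]
The Hecke relations take a form that does not involve the weight:
\begin{equation}\label{eq:hecke}
t_mt_n=\sum_{d\mid(m,n)}d^{-1}t_{mn/d^2}.
\end{equation}
Hence the $\Zp$-span $\hecke_k$ of the $t_n$ is a reduced, finite and flat $\Zp$-algebra. Its $\Qpbar$-points are the elements of $\mathcal N_k$, because this set is stable under Galois conjugation. It follows that $\phi\mapsto\sum\phi(t_n)q^n$ is an isomorphism
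\begin{equation}\label{eq:duality}
\Hom_{\Zp}(\hecke_k,\Zp)\xrightarrow{\ \sim\ }\calS_k:=\Zp[[q]]\cap\sum_{f\in\mathcal N_k}\Qpbar f^\flat.
\end{equation}
By \ref{V1} we have $\calS_k\subseteq\calV(M)$.

\begin{definition}
Let $\hecke_\infty=\varprojlim_k\hecke_k$, and let $\hecke$ be its local factor at the maximal ideal $\m$ that is the kernel of the map to $\F_p$ given by $t_n\mapsto a_n(E)/n$.
\end{definition}

By Carayol's theorem \cite{Car}, each $\hecke_{k,\m}$ carries a deformation of $\bar\rho$ that is unramified outside $Mp$, has determinant $\varepsilon$ and satisfies $\Tr(\Fr_\ell^{-1})=t_\ell$. Thus $\hecke$ is a quotient of Mazur's deformation ring. In particular it is Noetherian, and it carries a deformation $\T^\univ$.

\begin{definition}
A \emph{modular deformation} of $\bar\rho$ is a couple $(\calR,\T)$, where $\calR$ is a complete local Noetherian ring with finite residue field, equipped with a local homomorphism $\hecke\to\calR$, and $\T=\T^\univ\otimes_\hecke\calR$.
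\end{definition}

Although only forms of level prime to $p$ were used to define $\hecke$, it sees all $p$-adic eigenforms.

\begin{lemma}\label{lem:points}
Let $g$ be as in \ref{V2}, with $a_1=1$, and suppose that $g$ is an eigenform for the Hecke operators away from $Mp$. Then $t_n\mapsto a_n(g^\flat)$ defines a continuous ring homomorphism $\hecke_\infty\to\calO$.
\end{lemma}
\begin{proof}
By \ref{V3}, we have $g^\dagger\equiv h_m\bmod p^m$ for a cusp form $h_m$ on $\Gamma_0(M)$ whose weight $k$ is divisible by $2(p-1)p^m$. Then $n^{-k/2}\equiv1\bmod p^m$ for $p\nmid n$, so $g^\flat\equiv h_m^\flat\bmod p^m$.

The form $h_m$ is a linear combination of forms $f(q^d)$ with $f\in\mathcal N_k$ and $d\mid M$, and those with $d>1$ are killed by $\flat$. Thus $h_m^\flat\in\calS_k\otimes\calO$, and it defines a continuous functional on $\hecke_\infty$ by \eqref{eq:duality}. As the $t_n$ span a dense submodule, these functionals converge uniformly. The limit sends $t_n$ to $a_n(g^\flat)$. It is multiplicative because these numbers satisfy \eqref{eq:hecke}.
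\end{proof}

We say that a newform $f$ \emph{lifts} $\bar\rho$ if its level divides $Mp^a$ for some $a$ and the reduction of $V_f$ is isomorphic to $\bar\rho$. By the lemma, $(\calO,T_f)$ is then a modular deformation.

\subsection{The $p$-adic $L$-function}\label{sec:L}

We recall the construction of \cite{BDP}, in the form given to it by Brako\v cevi\'c and by Castella--Hsieh \cite[Section 3]{CH}. Let $N\mid M$, let $\fN$ be an ideal with $\calO_K/\fN\cong\Z/N$, and let $F\in\calV(N)$ satisfy $a_n(F)=0$ for $p\mid n$.

Let $A$ be an elliptic curve with complex multiplication by $\calO_K$. The Serre--Tate expansion of $F$ at $(A,A[\fN])$ is the Amice transform of a $W$-valued measure on $\Zp^\times$. One transports these measures, one for each ideal class, to the Galois group of the ring class tower of $p$-power conductor, adds them, and projects to $\Gamma$. The result is a $\Zp$-linear map
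\[
F\longmapsto L_\fN(F)\in W[[\Gamma]].
\]
For a non-trivial character $\chi$ of finite order and conductor $p^n$, one has
\begin{equation}\label{eq:values}
L_\fN(F)(\chi)=\mathfrak g(\chi)\sum_{\fa\in\mathrm{Pic}(\Z+p^n\calO_K)}\chi(\fa)\,F\bigl(\fa*A_n,(\fa*A_n)[\fN]\bigr).
\end{equation}
Here $A_n$ is a fixed curve with complex multiplication by $\Z+p^n\calO_K$, and $\mathfrak g(\chi)$ is a Gauss sum factor independent of $F$ and $\fN$. The character $\chi$ is evaluated on ideals through the reciprocity map. These values determine $L_\fN(F)$.

For a newform $f$ of weight $2r$ and level $Np^a$, put
\[
L(f)=L_\fN(f^\dagger)\in\calO_W[[\Gamma]],\qquad \fN=\fM+N\calO_K.
\]
This is the Bertolini--Darmon--Prasanna $p$-adic $L$-function of $f$. We normalize the variable so that $L(f)^2$ interpolates the central values $L(f/K,\chi,r)$ at the algebraic characters $\chi$ for which $V_f\otimes\chi$ has non-positive Hodge--Tate weights at $\p$. The other normalization in use is obtained by applying the inversion of $\Gamma$ to both sides of the main conjecture.

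The restrictions of $L_\fM$ to the modules $\calS_k$ define, by \eqref{eq:duality}, an element of $\varprojlim_k\hecke_k\otimes W[[\Gamma]]$. Let $\mathbf L_\fM\in\hecke_W[[\Gamma]]$ be its component at $\m$, and define $\mathbf L_{\bar\fM}$ in the same way. For $g$ as in Lemma \ref{lem:points} and belonging to $\m$, the element $\mathbf L_\fM$ specializes to $L_\fM(g^\flat)$, as one sees by passing to the limit over the forms $h_m$.

\begin{definition}
For a modular deformation $(\calR,\T)$, let $\calL(\T)\in\calR_W[[\Gamma]]$ be the image of $\mathbf L_\fM\mathbf L_{\bar\fM}$.
\end{definition}

We use this product instead of a square because each factor removes only half of the Euler factors at $M$. For a newform $f$, put
\[
\calE(f)=\prod_{\ell\mid M}\prod_{v\mid\ell}P_\ell(f,\gamma_v)\in\calO[[\Gamma]].
\]
This is non-zero modulo the maximal ideal of $\calO$. Indeed $P_\ell(f,0)=1$, and $\gamma_v\ne1$ is transcendental over $\F_p$ in $\F_p[[\Gamma]]$.

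\begin{lemma}\label{lem:analytic}
If $f$ is a newform lifting $\bar\rho$, then $\calL(T_f)=\pm\gamma\,\calE(f)L(f)^2$, where $\gamma\in\Gamma$ depends only on the tame level $N$ of $f$.
\end{lemma}
\begin{proof}
Let $v\mid\fM$ lie above $\ell$. The operator $B_\ell$ divides a curve by the subgroup of order $\ell$ of its level structure. On the points in \eqref{eq:values}, with level structure given by $\fM$, this is the map $A\mapsto A/A[v]=v*A$. Hence $B_\ell$ multiplies $L_\fM$ by $\gamma_v^{e}$, where the sign $e=\pm1$ depends only on the normalization of the reciprocity map. Likewise it multiplies $L_{\bar\fM}$ by $\gamma_{\bar v}^{e}$. By \eqref{eq:depletion} we get, for either value of $e$,
\[
L_\fM(f^\flat)L_{\bar\fM}(f^\flat)=\calE(f)\,L_\fN(f^\dagger)L_{\bar\fN}(f^\dagger).
\]

The Atkin--Lehner involution $w_N$ sends $(A,A[\fN])$ to $(\fN*A,(\fN*A)[\bar\fN])$. It commutes with depletion at $p$, and with $q\,d/dq$ up to a constant. Since $f$ is an eigenvector for $w_N$, so is $f^\dagger$, and therefore $f^\dagger\circ w_N=\pm f^\dagger$. Formula \eqref{eq:values} now gives $L_{\bar\fN}(f^\dagger)=\pm\gamma L_\fN(f^\dagger)$, where $\gamma^{\pm1}$ is the Artin symbol of $\fN$.
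\end{proof}

\subsection{Selmer complexes}\label{sec:selmer}

For a modular deformation $(\calR,\T)$, let $\T^\ac=\T\otimes_\calR\calR[[\Gamma]]$, where $G_K$ acts on the second factor through the tautological character. Let $\mathcal A=\Hom_{\mathrm{cont}}(\T^\ac,\mu_{p^\infty})$.

\begin{definition}
We put
\[
C(\T)=\Cone\Bigl(\RG(G_{K,S},\T^\ac)\to\bigoplus_{v\in S\smallsetminus\{\pbar\}}\RG(K_v,\T^\ac)\Bigr)[-1],\qquad X(\T)=H^2(C(\T)).
\]
\end{definition}

By Poitou--Tate duality \cite[Chapter 6]{Nek}, the Pontryagin dual of $X(\T)$ is the extended Selmer group of $\mathcal A$ that is strict at $\pbar$ and relaxed at the other primes of $S$. That is, there is an exact sequence
\[
0\to H^0(K_{\pbar},\mathcal A)\to X(\T)^\vee\to H^1(G_{K,S},\mathcal A)\to H^1(K_{\pbar},\mathcal A).
\]

\begin{proposition}\label{prop:square}
The complex $C(\T)$ is represented by a complex $\calR[[\Gamma]]^m\to\calR[[\Gamma]]^m$ in degrees $1$ and $2$. The determinant $\Delta(\T)$ of the differential generates the Fitting ideal of $X(\T)$. Up to units, it commutes with base change in $\calR$.
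\end{proposition}
\begin{proof}
The global and local cohomology complexes are perfect and commute with derived base change \cite[Proposition 1.6.5]{FK}. So it suffices to show that the cohomology over the residue field of $\calR[[\Gamma]]$ is concentrated in degrees $1$ and $2$ and has Euler characteristic zero.

The group $H^0$ is contained in $H^0(K,\bar\rho)$, and $H^3$ is dual to a subgroup of $H^0(K,\bar\rho^*(1))$. Both vanish, since $\bar\rho(G_K)\supseteq\SL_2(\F_p)$. The global Euler characteristic is $-2$. The local one is $-2$ at $\p$ and $0$ at the primes dividing $M$.
\end{proof}

\section{Iwasawa theory}\label{sec:iwasawa}

In this section we prove Theorem \ref{thm:A}. We first state the results on individual forms that we use, and express them in terms of $\Delta$ and $\calL$.

\subsection{Classical points}

For a newform $f$ lifting $\bar\rho$, take $\T=T_f$ above and let $X_\Gr(f)$ be the Pontryagin dual of
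\[
\ker\Bigl(H^1(G_{K,S},\mathcal A)\to\bigoplus_{v\in S\smallsetminus\{\p\}}H^1(K_v,\mathcal A)\Bigr).
\]
This is the Selmer module in the usual form of the main conjecture. Both of the following theorems are stated for $p$ and $K$ as in Assumption \ref{ass:main}.

\begin{theorem}[{Kobayashi--Ota \cite[Theorem 1.5]{KO}; see also \cite[Theorem 1.1]{LZ}}]\label{th:KO}
Let $f$ be a newform of weight $2r\ge2$ and level $N>3$, with $p\nmid N\varphi(N)$ and all primes dividing $N$ split in $K$. Suppose that the image of $G_\Q$ on a lattice in Deligne's representation of $f$ contains
\[
\{g\in\GL_2(\Zp):\det g\in(\Zp^\times)^{2r-1}\}.
\]
Then $X_\Gr(f)$ is torsion, and $L(f)^2\in\Char X_\Gr(f)\cdot\calO_W[[\Gamma]][1/p]$.
\end{theorem}

\begin{theorem}[{Burungale--Castella--Skinner \cite[Theorem 1.2.4]{BCS}; Hsieh \cite[Theorem B]{Hsi}}]\label{th:BCS}
Let $f_E$ be the newform of $E$. Then $X_\Gr(f_E)$ is torsion, its characteristic ideal is generated in $W[[\Gamma]]$ by $L(f_E)^2$, and $L(f_E)\notin pW[[\Gamma]]$.
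\end{theorem}

Theorem \ref{th:KO} applies to every newform $f$ of level $N\mid M$ lifting $\bar\rho$. The condition on the image is Proposition \ref{prop:image}. As for the level, $N$ is a multiple of the Serre conductor of $\bar\rho$. By level lowering \cite{Rib,Dia}, that conductor is the level of a newform of weight $2$, so it is at least $11$.

\begin{lemma}\label{lem:algebraic}
Let $f$ be a newform lifting $\bar\rho$, of any level at $p$. Then $X_\Gr(f)$ is torsion if and only if $\Delta(T_f)\ne0$. In this case
\[
(\Delta(T_f))=\calE(f)\cdot\Char X_\Gr(f).
\]
\end{lemma}
\begin{proof}
Write $T=T_f$ and $\Lambda=\calO[[\Gamma]]$.

\textbf{Step 1.} Let $v\mid M$ lie above $\ell$. Since $\gamma_v\ne1$, the operator $\Fr_v-1$ is injective on $H\otimes_\calO\Lambda$ for every unramified Galois module $H$ of finite type over $\calO$. Applying this to $T^{I_v}$ and $H^1(I_v,T)$, we get
\[
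H^0(K_v,T^\ac)=0,\qquad H^1(K_v,T^\ac)=(T^{I_v}\otimes\Lambda)/(\Fr_v-1).
\]
The second module has characteristic ideal $(P_\ell(f,\gamma_v^{-1}))$, and the product of these ideals over $v\mid M$ is $(\calE(f))$. By local duality $H^2(K_v,T^\ac)$ is of finite type over $\calO$, hence torsion over $\Lambda$.

\textbf{Step 2.} We show that $H^2(K_{\pbar},T^\ac)$ is finite. Otherwise, by local duality and after extending scalars, $V_f|_{G_{K_{\pbar}}}$ contains a character $\psi$ that factors through $\Gamma$. This character is de Rham at $\pbar$. Being anticyclotomic, it is de Rham at $\p$ as well, and so it comes from an algebraic Hecke character of weight $0$.

The Weil--Deligne representation of $\psi$ lies in the kernel of the monodromy operator on that of $V_f$. By Deligne's bounds and \cite{Sai}, the Frobenius weights on this kernel are $-1$, or $-2$ if the monodromy is non-zero. This is a contradiction.

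\textbf{Step 3.} Define $C'$ like $C(T)$, but with only the term $v=\p$ in the direct sum. The proof of Proposition \ref{prop:square} applies to $C'$. The definitions and Poitou--Tate duality give exact sequences
\begin{gather*}
H^1(C')\to\bigoplus_{v\mid M}H^1(K_v,T^\ac)\to X(T)\to H^2(C')\to\bigoplus_{v\mid M}H^2(K_v,T^\ac)\to0,\\
0\to X_\Gr(f)\to H^2(C')\to\bigoplus_{v\in S\smallsetminus\{\p\}}H^2(K_v,T^\ac)\to0.
\end{gather*}
All local terms are torsion. So if one of $X(T)$, $H^2(C')$ and $X_\Gr(f)$ is torsion, all three are. In that case $H^1(C')=0$, because $C'$ is given by a square matrix with non-zero determinant. Taking characteristic ideals and using Steps 1 and 2 gives the formula.
\end{proof}

\subsection{The main conjecture}

\begin{theorem}\label{th:universal}
For every modular deformation $(\calR,\T)$ of $\bar\rho$, the elements $\Delta(\T)$ and $\calL(\T)$ generate the same ideal of $\calR_W[[\Gamma]]$. Moreover, $X(\T)$ is a free $\calR$-module whose rank is finite and independent of $(\calR,\T)$.
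\end{theorem}
\begin{proof}
All objects commute with base change, so we may take $\calR=\hecke$. Write $\Delta=\Delta(\T^\univ)$ and $\calL=\calL(\T^\univ)$. Choose a generator of $\Gamma$ to identify $\hecke_W[[\Gamma]]$ with $\hecke_W[[X]]$. The ring $\hecke_W=\varprojlim_k\hecke_{k,\m}\otimes W$ is complete and local.

\textbf{Step 1.} By Theorem \ref{th:BCS} and Lemmas \ref{lem:analytic} and \ref{lem:algebraic}, we have
\begin{equation}\label{eq:anchor}
(\Delta(T_pE))=(\calE(f_E)L(f_E)^2)=(\calL(T_pE))
\end{equation}
in $W[[X]]$, and these ideals are not contained in $(p)$. Hence the image of $\Delta$ in $\F_p[[X]]$ is non-zero. Let $\lambda$ be its order of vanishing. Weierstrass division over $\hecke_W$ gives
\[
\calL=Q\Delta+J,\qquad Q\in\hecke_W[[X]],\quad J\in\hecke_W[X],\quad\deg J<\lambda.
\]

\textbf{Step 2.} We show that $J=0$. Let $f$ be a newform of level dividing $M$ that lifts $\bar\rho$, and let $Q_f$ and $J_f$ be the specializations at $f$. By Theorem \ref{th:KO} and Lemmas \ref{lem:analytic} and \ref{lem:algebraic}, there are $c\ge0$ and $G\in\calO_W[[X]]$ with $p^c\calL(T_f)=G\,\Delta(T_f)$. Thus
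\[
p^cJ_f=(G-p^cQ_f)\,\Delta(T_f).
\]
The left side is a polynomial of degree less than $\lambda$, while $\Delta(T_f)$ has Weierstrass degree $\lambda$. By uniqueness of Weierstrass division, $p^cJ_f=0$, and so $J_f=0$.

The ring $\hecke_{k,\m}$ embeds in the product of the coefficient rings of the forms $f\in\mathcal N_k$ that lift $\bar\rho$. This remains true after the flat base change to $W$. So the coefficients of $J$ vanish in $\hecke_{k,\m}\otimes W$ for every $k$, and $J=0$.

\textbf{Step 3.} We now have $\calL=Q\Delta$. By \eqref{eq:anchor}, the specialization of $Q$ at $E$ is a unit of $W[[X]]$. Since $\hecke_W[[X]]\to W[[X]]$ is a local homomorphism of local rings, $Q$ is a unit.

Finally, $X(\T^\univ)$ is killed by $\Delta$, hence finite over $\hecke$. It is the cokernel of a map of free $\hecke[[X]]$-modules that is injective modulo $\m$. By the local criterion of flatness it is flat, hence free, over $\hecke$. Reduction modulo $\m$ shows that its rank is $\lambda$.
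\end{proof}

\begin{remark}\label{rk:other}
The curve $E$ was used only through \eqref{eq:anchor} and the bound on the conductor. Let $\bar\rho\colon G_\Q\to\GL_2(\F_p)$ be any surjective representation with cyclotomic determinant and Serre conductor greater than $3$. The same proof shows that if the main conjecture holds, with vanishing $\mu$-invariant, for one newform lifting $\bar\rho$, then it holds for all modular deformations of $\bar\rho$. The results of the next section then hold as well.
\end{remark}

\section{Examples}\label{sec:examples}

We now specialize Theorem \ref{th:universal} to newforms and to Coleman families. In both cases the Euler factors at $M$ can be restored.

\subsection{Modular forms}

\begin{corollary}\label{cor:newforms}
Let $f$ be a newform lifting $\bar\rho$, of any even weight and any level at $p$. Then $X_\Gr(f)$ is of finite type over $\calO$, and
\[
\Char X_\Gr(f)=(L(f)^2)\quad\text{in }\calO_W[[\Gamma]].
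\]
\end{corollary}
\begin{proof}
By Lemma \ref{lem:points}, Theorem \ref{th:universal} applies to $(\calO,T_f)$. In particular $\Delta(T_f)$ is non-zero modulo the maximal ideal of $\calO$. Apply Lemmas \ref{lem:analytic} and \ref{lem:algebraic}, and cancel $\calE(f)$.
\end{proof}

For levels prime to $p$, this can also be approached by the congruence arguments of \cite{LMX,Ngu}. When $f$ has infinite slope there is no $U_p$-stabilization with which to make the Heegner cycles norm compatible. The divisibility that an Euler system would give comes here from Step 2 of the proof of Theorem \ref{th:universal}.

\subsection{Coleman families}\label{sec:coleman}

Let $f_0$ be a newform of weight $2r_0$ and level $N\mid M$ that lifts $\bar\rho$. Let $\alpha_0$ be a root of its Hecke polynomial at $p$ such that $(f_0,\alpha_0)$ is \emph{noble}, which means that $\alpha_0$ is a simple root and the $p$-stabilization is not $\theta$-critical. Let $\calF$ be the Coleman family through $(f_0,\alpha_0)$, over a smooth connected affinoid neighbourhood $V$ in the $N$-new eigencurve, as in \cite{JLZ}. We allow ourselves to shrink $V$.

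Choose the square root $\Theta$ of the weight character that equals $x\mapsto x^{r_0}$ at $f_0$. It defines a twist $V_\calF$ of the Galois representation of $\calF$ with determinant $\varepsilon$. Let $Z\subseteq V$ be the set of $p$-stabilizations of newforms $f$ of level $N$ and weight congruent to $2r_0$ modulo $2(p-1)$. It is Zariski dense, and $V_\calF$ specializes to $V_f$ at its points. After shrinking $V$ we have the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item There is a continuous map $\hecke\to\calO(V)$ with $V_\calF\cong\T^\univ\otimes_\hecke\calO(V)$. Indeed, the trace of $V_\calF$ defines a map from the deformation ring of $\bar\rho$. It factors through $\hecke$ because it does so at each point of $Z$. Two families of absolutely irreducible representations with the same trace are locally isomorphic.\label{C1}
\item For $\ell\mid M$, the inertia coinvariants of $V_\calF$ at $\ell$ are free. Hence inertia invariants commute with base change. Indeed, the conductor is constant on $Z$, so the dimension of the coinvariants at $f_0$ is the generic one.\label{C2}
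\item The $(\varphi,\Gamma)$-module of $V_\calF$ at $p$ has a triangulation with invertible graded pieces, whose submodule corresponds to the $U_p$-eigenvalue \cite[Section 6]{KPX}.\label{C3}
\end{enumerate}

Let $Y$ be the product of $V$ with the open disc of characters of $\Gamma$. Let $\mathbf V$ be the twist of $V_\calF|_{G_K}$ by the tautological character, viewed as a sheaf on $Y$. For $v\mid p$, \ref{C3} gives an exact sequence $0\to D_v^+\to D_v\to D_v^-\to0$, where $D_v$ is the $(\varphi,\Gamma)$-module of $\mathbf V$ at $v$.

\begin{definition}
Let $C_{+,+}$ be the Selmer complex of $\mathbf V$, in the sense of Pottharst \cite{Pot}, with the unramified conditions at $v\mid M$ and the conditions $\RG(K_v,D_v^+)$ at $v\mid p$. Put $\calH^i=H^i(C_{+,+})$. For $y\in Y$, the \emph{Selmer group at $y$} is $H^1(C_{+,+}\otimes^{\mathbf L}k(y))$.
\end{definition}

We also need the complex $C_{0,+}$, in which the condition at $\p$ is replaced by zero, and the complex $C_{0,\emptyset}$, in which moreover the condition at $\pbar$ is relaxed. By \cite{Pot} and \cite[Theorem 4.4.5]{KPX}, these complexes are perfect, commute with base change and satisfy global duality. Writing $P^+=\RG(K_\p,D_\p^+)$ and $P^-=\RG(K_{\pbar},D_{\pbar}^-)$, we have exact triangles
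\begin{equation}\label{eq:triangles}
C_{0,+}\longrightarrow C_{+,+}\xrightarrow{\ \loc_\p\ }P^+,\qquad
P^-[-1]\xrightarrow{\ \partial\ }C_{0,+}\longrightarrow C_{0,\emptyset}.
\end{equation}

The conjugate of $\mathbf V$ under complex conjugation is $\mathbf V^*(1)$. Combined with local and global duality, this gives isomorphisms
\begin{equation}\label{eq:selfdual}
C_{+,+}\cong C_{+,+}^*[-3],\qquad P^-\cong(P^+)^*[-2],
\end{equation}
where $*$ is the derived dual. Under them the composite $P^-[-1]\to C_{0,+}\to C_{+,+}$ is, up to sign, the transpose of $\loc_\p$. Every fibre of $\mathbf V$ is irreducible, so the fibres of $C_{+,+}$ have no $H^0$, and by duality no $H^3$. Thus $C_{+,+}$ is locally a complex of free modules in degrees $1$ and $2$.

The construction of Section \ref{sec:L}, with coefficients in $\calO(V)$, gives a function $L(\calF)=L_\fN(\calF^\dagger)$ on the base change $Y_W$ of $Y$ to $W[1/p]$. It specializes to $L(f)$ on $Z$. Up to a unit, it is the two-variable $p$-adic $L$-function of \cite[Theorem 7.3.3]{JLZ}.

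Let $\Reg\colon H^1(P^+)\to\calO_{Y_W}$ be Perrin-Riou's regulator, the map induced by $1-\varphi$ on the rank one module $D_\p^+$. Generically, $P^+$ has one-dimensional cohomology, concentrated in degree $1$. We use that $\Reg$ induces an isomorphism
\begin{equation}\label{eq:epsilon}
{\det}^{-1}(P^+)\otimes\calO_{Y_W}\xrightarrow{\ \sim\ }\calO_{Y_W}.
\end{equation}
This is the local $\varepsilon$-isomorphism in rank one \cite[Section 4]{Nak17}. Away from the exceptional points, where the fibre of $P^+$ has an $H^0$ or an $H^2$, it just says that $\Reg$ is an isomorphism after extending scalars.

\begin{theorem}[{Jetchev--Loeffler--Zerbes \cite[Theorems A and B, Section 6]{JLZ}}]\label{th:JLZ}
If $V$ is small enough, there is a section $z_\calF$ of $\calH^1$ with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $f\in Z$ have weight $2r$, and let $\chi$ be an algebraic character of $\Gamma$ of infinity type $(j,-j)$ with $|j|<r$. Then the value of $z_\calF$ at $(f,\chi)$ is a scalar multiple of the generalized Heegner class $z_{f,\chi}\in H^1(K,V_f\otimes\chi)$.
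\item $\Reg(\loc_\p z_\calF)=L(\calF)$, up to a unit.
\end{enumerate}
\end{theorem}

For a torsion coherent sheaf on the smooth surface $Y$, we denote by $\Char$ the invertible ideal defined by its lengths at the points of codimension one.

\begin{theorem}\label{th:coleman}
The sheaf $\calH^1$ is invertible, $\calH^1/\calO_Yz_\calF$ is torsion, $\calH^2$ has rank one, and
\[
\Char(\calH^2_\tors)=\Char(\calH^1/\calO_Yz_\calF)^2.
\]
\end{theorem}
\begin{proof}
It suffices to check the ranks and the lengths over $B$, the localization at a height one prime of the ring of an affinoid open subset of $Y_W$. We base change all complexes to this discrete valuation ring. Write $C=C_{+,+}$, $z=z_\calF$ and $l=\ord_BL(\calF)$.

For a perfect complex $P$ with torsion cohomology, put $e(P)=\sum(-1)^i\length H^i(P)$. For a morphism $g$ of perfect complexes that becomes an isomorphism over the fraction field, put $e(g)=e(\Cone g)$. This number is additive under composition, and $e(g^*[-3])=-e(g)$.

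\textbf{Step 1.} We show that $l<\infty$ and $e(\partial)=2l$. By \ref{C2}, the elements $\calE(f)$ interpolate to a non-zero function $\calE(\calF)$ on $Y$. The sign in Lemma \ref{lem:analytic} is constant on a Zariski dense subset of $Z$. So under \ref{C1} the element $\calL(\T^\univ)$ maps to a unit times $\calE(\calF)L(\calF)^2$. By Theorem \ref{th:universal} the same holds for $\Delta(\T^\univ)$, whose image is non-zero above every point of $V$. Hence $l<\infty$.

Let $C_B$ be the base change of $C(\T^\univ)$ to $B$. We have just shown that $e(C_B)=\ord_B\calE(\calF)+2l$. By the base change theorems of \cite[Section 1]{Pot}, $C_B$ is the Selmer complex of $\mathbf V$ that is relaxed at $\pbar$ and has zero conditions at the other primes of $S$. So there is an exact triangle
\[
C_B\longrightarrow C_{0,\emptyset}\longrightarrow\bigoplus_{v\mid M}\bigl[\mathbf V^{I_v}\xrightarrow{\Fr_v-1}\mathbf V^{I_v}\bigr],
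\]
with the last complexes in degrees $0$ and $1$. The last term has $e=-\ord_B\calE(\calF)$. Therefore $C_{0,\emptyset}$ has torsion cohomology, and $e(\partial)=e(C_{0,\emptyset})=2l$.

\textbf{Step 2.} View $z$ as a morphism $B[-1]\to C$ and let $\bar C$ be its cone. By Theorem \ref{th:JLZ}(ii) and \eqref{eq:epsilon}, the morphism $\loc_\p\circ z\colon B[-1]\to P^+$ is generically an isomorphism, and $e(\loc_\p\circ z)=-l$.

Let $\iota$ be the composite $C_{0,+}\to C\to\bar C$. By the octahedral axiom and the first triangle in \eqref{eq:triangles}, its cone is isomorphic to the cone of $\loc_\p\circ z$. Hence $\iota$ is generically an isomorphism, and $e(\iota)=-l$.

\textbf{Step 3.} By \eqref{eq:selfdual}, the transpose of $z$ is a morphism $C\to B[-2]$. Its composite with $z$ lies in $\Hom(B[-1],B[-2])=0$, so it factors through a morphism $w\colon\bar C\to B[-2]$. The composite
\[
P^-[-1]\xrightarrow{\ \partial\ }C_{0,+}\xrightarrow{\ \iota\ }\bar C\xrightarrow{\ w\ }B[-2]
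\]
is, up to sign, the transpose of $\loc_\p\circ z$. So $w$ is generically an isomorphism, which proves that $H^1(C)/Bz$ is torsion and that $H^2(C)$ has rank one. Additivity gives $l=2l-l+e(w)$, that is, $e(w)=0$.

\textbf{Step 4.} The cohomology groups of $\Cone(w)$ in degrees $0$, $1$ and $2$ are
\[
H^1(C)/Bz,\qquad H^2(C)_\tors,\qquad\operatorname{coker}\bigl(H^2(C)\to B\bigr),
\]
where the last map is the pairing with $z$. Since $H^1(C)=\Hom(H^2(C),B)$ by \eqref{eq:selfdual}, the first and third groups have the same length. Thus $e(w)=0$ reads
\[
\length H^2(C)_\tors=2\length(H^1(C)/Bz).
\]
Finally, $\calH^1$ is locally the kernel of a map of free modules. It is therefore reflexive of rank one on a smooth space, hence invertible.
\end{proof}

The equality of Theorem \ref{th:coleman} concerns divisors. Self-duality turns it into a statement about every point.

\begin{corollary}\label{cor:converse}
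For every $y\in Y$, the class $z_\calF(y)$ is non-zero if and only if the Selmer group at $y$ has dimension one. In particular, for $(f,\chi)$ as in Theorem \ref{th:JLZ}\emph{(i)},
\[
\dim H^1_{\mathrm f}(K,V_f\otimes\chi)=1\quad\Longrightarrow\quad z_{f,\chi}\ne0.
\]
\end{corollary}
\begin{proof}
Let $B$ be the local ring of $Y$ at $y$, which is regular and hence factorial. Represent $C_{+,+}$ by a minimal complex $d\colon B^m\to B^m$. Then $m$ is the dimension of the Selmer group at $y$, and $d$ has generic corank one.

Let $u$ and $u'$ generate the kernels of $d$ and of its transpose. The coordinates of each are coprime, so the adjugate matrix is $\adj(d)=\tau\,u\,{}^tu'$ for some $\tau\in B$. Here $\tau$ is the greatest common divisor of the minors of size $m-1$, so it generates $\Char(\calH^2_\tors)$ at $y$.

Write $z_\calF=bu$. Theorem \ref{th:coleman} says that $\tau$ is a unit times $b^2$. By \eqref{eq:selfdual} and the uniqueness of minimal complexes, $u'=gu$ for some $g\in\GL_m(B)$. Absorbing the unit in $g$, we get
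\[
\adj(d)=z_\calF\;{}^t(gz_\calF).
\]
So $z_\calF(y)\ne0$ if and only if $\adj(d)(y)\ne0$. As $d(y)=0$, this happens exactly when $m=1$.

Let now $y=(f,\chi)$ with $|j|<r$. At both primes above $p$, the Hodge--Tate weight of $D_v^+$ is $r\pm j>0$ and that of $D_v^-$ is $1-r\pm j\le0$. Also, $V_f\otimes\chi$ is potentially crystalline and pure of weight $-1$. Hence $H^0(K_v,D_v^-)=0$ and $H^1(K_v,D_v^+)=H^1_{\mathrm f}(K_v,V_f\otimes\chi)$ at $y$ \cite[Section 3]{Pot}. The Selmer group at $y$ is therefore $H^1_{\mathrm f}(K,V_f\otimes\chi)$, and the last claim follows from Theorem \ref{th:JLZ}(i).
\end{proof}

\begin{remark}
Let $f$ be a newform of level prime to $p$ lifting $\bar\rho$, whose Hecke polynomial at $p$ has distinct roots. A root of smallest valuation gives a noble stabilization. So the last assertion of Corollary \ref{cor:converse} holds for every such $f$, whatever its weight and slope.
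\end{remark}

\appendix

\section{Images of lifts of $\bar\rho$}\label{app:image}

We check here that the hypothesis of Theorem \ref{th:KO} on the Galois image holds for all lifts of $\bar\rho$.

\begin{proposition}\label{prop:image}
Let $\rho\colon G_\Q\to\GL_2(\calO)$ be a continuous lift of $\bar\rho$ with determinant $\varepsilon$. After conjugation, the image $G$ of $\rho$ contains $\GL_2(\Zp)$. Consequently, for $r\ge1$, the images of $\rho\otimes\varepsilon^{r-1}$ and of its dual contain $\{g\in\GL_2(\Zp):\det g\in(\Zp^\times)^{2r-1}\}$.
\end{proposition}
\begin{proof}
For $p\ge7$, a closed subgroup of $\GL_2(\calO)$ whose reduction contains $\SL_2(\F_p)$ contains a conjugate of $\SL_2(\Zp)$ \cite[Main Theorem]{Man}. So we may assume that $G\supseteq\SL_2(\Zp)$. The reduction of $G$ is still $\GL_2(\F_p)$, because the normalizer of $\SL_2(\F_p)$ consists of the scalar multiples of elements of $\GL_2(\F_p)$.

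Let $\zeta$ generate $\mu_{p-1}\subset\Zp^\times$ and put $\delta=\operatorname{diag}(\zeta,\zeta^{-1})\in G$. The preimage in $G$ of the diagonal torus of $\GL_2(\F_p)$ is an extension of that torus by a pro-$p$ group. By the Schur--Zassenhaus theorem it has a complement containing $\delta$. This complement commutes with $\delta$, so it is diagonal, and it equals $\mu_{p-1}\times\mu_{p-1}$.

Next, the image $G'$ of $G$ in $\PGL_2(\calO)$ has no quotient of order $p$. Indeed, $\PGL_2(\F_p)$ has none, and the other graded pieces of the congruence filtration of $G'$ are sums of copies of the adjoint representation of $\SL_2(\F_p)$, which is irreducible and non-trivial. It follows that the scalars in $G$ surject onto $\Zp^\times/\mu_{p-1}$ under the determinant. Hence they contain $1+p\Zp$.

The subgroups found so far generate $\GL_2(\Zp)$. For the last claim, the map $g\mapsto\det(g)^{r-1}g$ is the identity on $\SL_2(\Zp)$ and raises determinants to the power $2r-1$. Its image on $\GL_2(\Zp)$ is therefore the stated group, which is stable under inverse transpose.
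\end{proof}

\end{document}
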